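\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ddv}{\operatorname{div}\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\lo}{\mathfrak l}
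\newcommand{\step}[1]{\smallskip\noindent\texttt{#1}}

\title{Non-conservation of the classical helicity\\ for H\"older solutions of the Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\alpha<\frac{\sqrt{17}-3}{2}\approx0.56$ we construct weak solutions $u\in C_tC^\alpha_x$ of the unforced Euler equations on $\T^3$ whose helicity is not constant. For $\alpha>1/2$ the helicity is the classical $H^{1/2}$ pairing, and the kinetic energy is conserved. This proves a conjecture of Buckmaster and Vicol in a class strictly above the Onsager exponent. The Reynolds stress is cancelled by permanent clusters of vortices, which are steered by chaotic scattering.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Smooth solutions of the incompressible Euler equations
\begin{equation}\label{euler}
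\partial_tu+\dv(u\otimes u)+\nabla\mathsf p=0,\qquad \dv u=0
\end{equation}
on $\T^3$ conserve the kinetic energy and, as Moreau \cite{Mor} and Moffatt \cite{Mof} observed, the helicity
\[
H(u)=\int_{\T^3}u\cdot\curl u\,dx .
\]
The helicity extends continuously to $H^{1/2}$, and hence to $C^\alpha$ for every $\alpha>1/2$.

\subsection{Motivation and background}
Energy is conserved by weak solutions in $C^\alpha$ with $\alpha>1/3$ \cite{CET}, and this can fail for $\alpha<1/3$ \cite{Ise,BDSV}. Helicity is conserved for $\alpha>2/3$; see \cite{CCFS} and also \cite{Chae,DR}. Buckmaster and Vicol \cite[Conjecture 2.7]{BV} conjectured that there are weak solutions in $C_tH^{1/2}$ with non-constant helicity.

The intermittent schemes of \cite{BMNV,NV} reach $H^\beta$ for all $\beta<1/2$. Building on them, Giri, Kwon and Novack \cite{GKN} defined a generalized helicity for certain fields below $H^{1/2}$ and showed that it can be prescribed. Their solutions lie below both $H^{1/2}$ and the Onsager exponent. They leave open the conjecture, and with it the following stronger question.

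\smallskip
\noindent\textbf{Question:} Can the helicity vary along a weak solution in $C_tC^\alpha$ with $\alpha>1/2$?
\smallskip

Such a solution must send helicity to infinite frequency without sending any energy there. This rules out the usual Nash iterations descending from \cite{DLS}, which create and remove oscillations at will. Above the Onsager exponent, convex integration has been carried out with an external force \cite{BHP}. The recent unforced constructions of singularities \cite{AlBC} and of non-unique planar flows \cite{Choi,Coi,HQSZ} address different questions.

\subsection{Main results}
Set $\alpha_*=(\sqrt{17}-3)/2=0.5615\ldots$

\begin{theorem}\label{main}
Let $1/2<\alpha<\alpha_*$, $T>0$, $\varepsilon>0$ and $h\in C([0,T])$. There is a weak solution $u\in C([0,T];C^\alpha(\T^3))$ of \eqref{euler} such that
\[
|H(u(t))-h(t)|<\varepsilon\qquad\text{for all }t\in[0,T].
\]
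In particular, there are weak solutions in $C_tC^\alpha\subset C_tH^{1/2}$ with constant energy and non-constant helicity.
\end{theorem}

The solutions have the form $u=(v,\theta)(x_1,x_2,t)$, where $v$ is a planar Euler flow and $\theta$ is transported by $v$. Then $H(u)=2\langle\curl v,\theta\rangle$, so Theorem \ref{main} is the case $\alpha=\beta$ of the next result.

\begin{theorem}\label{planar}
Let $0<\beta<1$ and $1-\beta<\alpha<\frac{2-\beta}{2+\beta}$, and let $T,\varepsilon,h$ be as above. There are a weak solution $v\in C([0,T];C^\alpha(\T^2))$ of the two-dimensional Euler equations and a weak solution $\theta\in C([0,T];C^\beta(\T^2))$ of $\partial_t\theta+\dv(v\theta)=0$ such that $|\langle\curl v(t),\theta(t)\rangle-h(t)|<\varepsilon$ for all $t$.
\end{theorem}

\begin{remark}[\textbf{Kelvin's theorem}]
The pairing $\langle\curl v,\theta\rangle$ is an average of circulations around the level curves of $\theta$, which are material curves. Taking $\beta$ small, this form of Kelvin's theorem fails in $C^\alpha$ for every $\alpha<1$.
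\end{remark}

\begin{remark}[\textbf{What is not proved}]
We do not reach the exponent $2/3$. The range $\alpha_*\le\alpha\le2/3$ remains open.
\end{remark}

\subsection{Ideas of the proof}

\subsubsection*{Stress crosses a fractal through the pressure}
The scalar $\theta$ is locally constant away from a set $\cC$, the \emph{carpet}, made of curves of dimension about $2-\beta$. Modulo a pressure, every stress can be moved off $\cC$, with size about $d^{2-\beta}$ at distance $d$ from it. This is a form of Whitney's example of a function which is not constant on a connected set of critical points \cite{Whi}. For the role of that example in planar transport see \cite{ABC}.

The stress is then cancelled by eddies of speed $U$ and size $\ell$, with $U^2\approx d^{2-\beta}$. Their stream function has size $U\ell$, so the flow of the carpet stays Lipschitz if $U\ell\ll d^2$. These two relations give $U=\ell^{(2-\beta)/(2+\beta)}$.

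\subsubsection*{Steering without a force}
Each eddy is a cluster of six vortices with a small, fast dipole bouncing among them. The scattering is so unstable that every itinerary of the dipole is realized by some initial datum, and the itinerary acts as a control on the cluster. This is an anti-integrable limit in the sense of \cite{AA,BM}. See \cite{AGO} for vortex--dipole scattering and \cite{AHY} for external control of point vortices. Moving dipoles were used as convex integration building blocks in \cite{BCK}.

\subsubsection*{Conservation laws}
A cluster cannot change its own impulse, angular impulse or energy. Neighbouring clusters exchange these quantities through oscillating quadrupoles. To prevent a slow drift, each error is followed by a correction with opposite moments in time, as in high-order sigma--delta quantization \cite{DD}. The previous vorticity is carried by the clusters as small net circulations. Its discretization uses a height function, as for domino tilings \cite{Thu}.

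\subsubsection*{Smoothing and iterating}
The point vortices are replaced by smooth cores, using an expansion of the kind found in \cite{Gal,DPMW}. The next step then discretizes the whole flow again at a finer scale.

\section{Inductive assumptions}

\subsection{General notations and parameters}
By scaling we may work on $\T^2=\R^2/(100\Z)^2$ and $t\in[0,1]$, and we may assume that $h$ is smooth. We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. A stream function $\Psi$ has velocity $v=\nabla^\perp\Psi$, vorticity $\omega=\Delta\Psi$ and material derivative $D_t=\partial_t+v\cdot\nabla$. A \emph{stress} is a traceless symmetric matrix field. If $e$ has mean zero, then
\[
\mathcal Re=2(\nabla^2\Delta^{-2}e)^\circ
\]
is a stress with $\ddv\mathcal Re=e$. Here $^\circ$ denotes the traceless part.

The parameters are chosen in the following order.
\begin{enumerate}[(i)]
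\item Choose $\sigma$, $\beta'\in(\beta,1)$ and $D$ with $\alpha<\frac{2\sigma-1}{2\sigma+1}$ and $\max(1,2-1/\sigma)<D<2-\beta'$. This is possible because $\alpha<\frac{2-\beta}{2+\beta}$.
\item Let $p\ge10$ be the absolute constant of Proposition \ref{shadow}, and let $\mathsf a=1000p(1+\sigma)$. Choose $\kappa>0$ with $100\,\mathsf a\kappa<1-\sigma(2-D)$.
\item Choose a large integer $N$.
\item Choose a large odd integer $\mathsf m$. Put $\mathsf n=\lceil(100\mathsf m)^{\beta'/(1-\beta')}\rceil$, $L=100\mathsf m\mathsf n$ and $\ell_k=L^{-k}$. Then $\mathsf n\ge L^{\beta'}$ and $\mathsf m^2\mathsf n\ge cL^{2-\beta'}$.
\item Choose $\epsilon_*>0$ small, and finally $K_0$ large.
\end{enumerate}
Define
\[
\Lambda_q=K_q^\kappa,\qquad K_{q+1}=\Lambda_q^{p+4}K_q,\qquad\Theta_q=\Lambda_q^{\mathsf a},\qquad d_q=\ell_{k_q},\qquad\delta_q=d_q^2K_q\Theta_q^{-3},
\]
where $k_q$ is the least integer with $\ell_{k_q}\le(K_0/K_q)^\sigma$. Then
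\begin{equation}\label{pars}
\Theta_q^{100}\le K_q,\qquad
\frac{K_{q+1}}{K_q},\ \frac{d_q}{d_{q+1}},\ \frac{\Theta_{q+1}}{\Theta_q}\le\Theta_q^{1/100},\qquad
\Big(\frac{d_{q+1}}{d_q}\Big)^D\delta_q=o(\delta_{q+1}),
\end{equation}
where $o(\cdot)$ refers to $K_0\to\infty$ and is uniform in $q$.

\subsection{The carpet}
In this subsection distances are measured in the maximum norm. We define a family $\cG_k$ of disjoint simple closed paths in the lattice $\ell_k\Z^2$. Let $\cG_0$ consist of the boundary of $[0,10]^2$. To pass from $\cG_k$ to $\cG_{k+1}$, rescale so that $\ell_k=1$, and do the following.

First, replace the segment $[0.5,0.6]$ of each edge by a square wave of height $1/10$, with $\mathsf m+1$ teeth spaced $1/(10\mathsf m)$ apart. Second, replace each resulting loop by its $\mathsf n$ inner parallel curves at distances $1/L,\dots,\mathsf n/L$.

All descendants of a loop in $\cG_k$ stay within $\ell_k/4$ of it. Outside that neighbourhood they enclose the same points as the loop does. Set
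\[
\cC=\bigcap_k\{\dist(\cdot,\cG_k)\le\ell_k/4\},\qquad
\theta_0(x)=\lim_{k\to\infty}\mathsf n^{-k}\#\{\text{loops of $\cG_k$ enclosing }x\}.
\]
Every point of $\cG_k$ is within $\ell_k$ of $\cC$, and $\theta_0$ is locally constant off $\cC$. A square of side $\ell_k$ meets the neighbourhoods of boundedly many loops of $\cG_k$. So $\theta_0$ oscillates on it by at most $C\mathsf n^{-k}$, and $\theta_0\in C^{\beta'}$.

Let $Z_k$ be the union of the closed squares of the grid $(\ell_k/3)\Z^2$ that do not touch $\cG_k$. This set is at distance at least $\ell_k/12$ from $\cC$, and its complement is within $4\ell_k/3$ of $\cC$. It has no \emph{corner contacts}: no vertex of the grid belongs to exactly two diagonally opposite squares of $Z_k$.

\subsection{Inductive bounds}
Let $\varsigma_+$ and $\varsigma_-$ be smooth bumps of unit mass, supported in the unit disks centred at $(5,5)$ and $(50,50)$. Put
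\[
\psi_0=\epsilon_*h(t)\Delta^{-1}(\varsigma_+-\varsigma_-).
\]
At stage $q$ we have a smooth stream function $\Psi_q=\psi_0+\dots+\psi_q$. Let $\psi_i^\flat$ be the radial mollification of $\psi_i$ at scale $d_i/100$, with $\psi_0^\flat=\psi_0$, and let $\psi_i^\sharp=\psi_i-\psi^\flat_i$. Let $\Phi^q_t$ be the flow of the stream function $\Psi_q^\flat=\sum_{i\le q}\psi_i^\flat$, and let $\cC_q(t)=\Phi_t^q(\cC)$.

\begin{hypothesis}[\textbf{Increments}]\label{H1}
For $1\le i\le q$ we have $\supp\Delta\psi_i(t)\subset\Phi^{i-1}_t(Z_{k_i})$ and
\[
|\psi_i|\le d_i^2\Theta_i^{-1/2},\qquad|\nabla\psi_i|\le d_iK_i^{1/2},\qquad|\nabla^2\psi_i|\le2K_i.
\]
\end{hypothesis}

\begin{hypothesis}[\textbf{Trajectories}]\label{H2}
Any two trajectories $X,Y$ of $v_q$ satisfy $|\partial_t^j(X-Y)|\le K_q^j|X-Y|$ for $1\le j\le N$.
\end{hypothesis}

With $D_t$ taken along $v_q$, define
\[
\|A\|_{k,q}=\max_{j\le N,\ i+j\le N+4}\ell_k^{\,i}(\Lambda_qK_q)^{-j}\|D_t^j\nabla^iA\|_\infty.
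\]

\begin{hypothesis}[\textbf{Stress}]\label{H3}
We have $D_t\omega_q=\ddv(A_q+B_q)$ for two stresses $A_q$ and $B_q$. The first is supported within $100Ld_q$ of $\cC_q(t)$ and satisfies $\|A_q\|_{k_q,q}\le\delta_q$. The second vanishes within $d_q/1000$ of $\cC_q(t)$ and satisfies
\[
|B_q|\le\delta_q,\qquad|D_t^j\dv B_q|\le d_qK_q^{1+j}\quad(j\le N),\qquad|B_q:\nabla^2\Psi_q|\le d_q^2K_q\Theta_q^{-3/2}.
\]
\end{hypothesis}

Hypothesis \ref{H1} gives $|\nabla^2\Psi_q^\flat|\le C\epsilon_*$ and $|\Phi^q-\Phi^{i-1}|=o(d_i)$ for $1\le i\le q$. Hence $|\nabla\Phi^q-\mathrm{Id}|\le C\epsilon_*$. By the mean value property,
\begin{equation}\label{quiet}
\psi_i^\sharp\text{ and }\Delta\psi_i\text{ vanish within $d_i/20$ of }\cC_q(t),\qquad i\le q.
\end{equation}
In particular, the points of the carpet move along trajectories of $v_q$.

We shall use the following cutoffs. Given $\ell\le1$, choose a maximal $\ell$-separated set $\{y_\nu\}\subset\cC$ and put $Y_\nu(t)=\Phi^q_t(y_\nu)$. Let $\vartheta$ equal $1$ on the disk of radius $3$ and vanish outside the disk of radius $4$. Set
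\begin{equation}\label{cutoffs}
\vartheta_\nu=\vartheta\Big(\frac{x-Y_\nu}{\ell}\Big)\prod_{\nu'<\nu}\Big(1-\vartheta\Big(\frac{x-Y_{\nu'}}{\ell}\Big)\Big).
\end{equation}
Then $\sum\vartheta_\nu=1$ within $\ell$ of $\cC_q(t)$, and $|D_t^j\nabla^i\vartheta_\nu|\le C\ell^{-i}K_q^j$.

\subsection{Iterative proposition and proof of the main theorems}

\begin{proposition}[\textbf{Iterative proposition}]\label{iter}
If Hypotheses \ref{H1}--\ref{H3} hold at stage $q$, then there is $\psi_{q+1}$ for which they hold at stage $q+1$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{main} and \ref{planar}]
At stage $0$, split $\mathcal R(D_t\omega_0)$ with the cutoffs \eqref{cutoffs}. The hypotheses hold once $K_0$ is large, so we may iterate. Since
\[
\|\nabla\psi_q\|_{C^\alpha}\le C(d_qK_q^{1/2})^{1-\alpha}K_q^\alpha
\]
and $\alpha<\frac{2\sigma-1}{2\sigma+1}$, the fields $v_q$ converge in $C_tC^\alpha$ to some $v$. As $\delta_q\to0$, the distribution $\partial_tv+\dv(v\otimes v)$ has zero curl. It also has zero mean, so it is a gradient.

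The flows $\Phi^q$ converge to the flow $\Phi$ of the Lipschitz field $\nabla^\perp\sum\psi_i^\flat$. This field transports $\theta=\theta_0\circ\Phi_t^{-1}\in C_tC^\beta$. By \eqref{quiet}, $\theta$ is locally constant near $\supp\psi_i^\sharp$, so $\dv(\theta\nabla^\perp\psi_i^\sharp)=0$. Hence $v$ transports $\theta$.

We have $\langle\Delta\psi_0,\theta\rangle=\epsilon_*h$. For $i\ge1$, $\theta$ agrees on $\supp\Delta\psi_i$ with its mollification at scale $d_i/100$. Integrating by parts twice gives
\[
|\langle\Delta\psi_i,\theta\rangle|\le Cd_i^{\beta-2}\|\psi_i\|_\infty\le C\Theta_i^{-1/2}.
\]
The pairing is continuous on $C^{\alpha-1}\times C^\beta$ because $\alpha+\beta>1$. Taking $K_0$ large and dividing $\theta$ by $\epsilon_*$ proves Theorem \ref{planar}.

Finally, $\alpha<\frac{2-\alpha}{2+\alpha}$ is equivalent to $\alpha<\alpha_*$. So Theorem \ref{main} follows by applying Theorem \ref{planar} with $\beta=\alpha$ and the profile $h/2$. The energy is constant by \cite{CET}.
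\end{proof}

\section{Proof of the iterative proposition}

\subsection{Moving a stress off the carpet}

\begin{lemma}\label{push}
Rescale so that $\ell_k=1$, and let $y\in\cC$. There are linear maps $a\mapsto a^Z$ and $a\mapsto a'$, from stresses supported within $4$ of $y$ to stresses supported within $20$ of $y$, with the following properties. We have $\ddv a=\ddv(a^Z+a')$, the stress $a^Z$ vanishes within $0.38/L$ of $\cG_{k+1}$ in the maximum norm, and
\[
\|a^Z\|_{C^i}\le C_{i,L}\|a\|_\infty,\qquad\|\nabla^ia'\|_\infty\le C_iL^{i+\beta'-2}\|a\|_{C^{\max(i,4)}}.
\]
The constants $C_i$ do not depend on $L$.
\end{lemma}

\begin{proof}
Let $Q$ be a lattice square of side $12$ containing the disk of radius $5$ about $y$. Let $Q^*$ be the concentric open square of side $16$. Let $\mathcal P$ be the set of points at maximum-norm distance more than $0.4/L$ from $\cG_{k+1}$. We claim that every smooth stress $a$ supported in $Q$ is a sum $a_1+a_2+a_3$ of smooth stresses compactly supported in $Q^*$, where
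\begin{equation}\label{claim}
\supp a_1\subset\mathcal P,\qquad\ddv a_2=0,\qquad\|a_3\|_\infty\le CL^{\beta'-2}\|a\|_{C^2}.
\end{equation}

\step{Step 1: Duality.} By the Hahn--Banach theorem it suffices to bound $\langle a,\mu\rangle$, where $\mu$ is a stress-valued measure on $Q^*$ which vanishes on $\mathcal P$ and annihilates every admissible $a_2$. Identify stresses with complex functions so that $(\nabla^2\varphi)^\circ$ corresponds to $\partial_z^2\varphi$, and solve $\partial_z^2\varphi=\mu$.

Testing with $a_2=i\partial_z^2\chi$ for real $\chi$ shows that $\im\varphi$ is biharmonic. By Goursat's formula it is the imaginary part of an element of $\ker\partial_z^2$. So we may take $\varphi$ real. On each component of $\mathcal P\cap Q^*$ it is then a linear combination of $1,x_1,x_2,|x|^2$.

\step{Step 2: Rigidity.} Each square $S$ of the grid $L^{-1}\Z^2$ has a central subsquare in $\mathcal P$, on which $\varphi$ equals a polynomial $P_S$. The third derivatives of $\varphi$ are linear combinations of first derivatives of $\mu$. Use Taylor's formula of order three, averaged over base points in the subsquare, and integrate by parts once. This gives
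\[
\|\varphi-P_S\|_{L^\infty(S\cup S')}\le C|\mu|(S\cup S')
\]
for adjacent squares $S,S'$. If their common edge is not in $\cG_{k+1}$, then $P_S=P_{S'}$.

Call the part of a loop of $\cG_{k+1}$ that descends from one edge of $\cG_k$ an \emph{arc}. The loops are simple and disjoint, so $P_S$ is constant along each side of an arc. Let $J$ be the jump across the arc. The teeth of the arc contain at least $\mathsf m^2\mathsf n$ edges. As $\mathsf m\to\infty$ these become equidistributed in a square of side $1/10$. Since $J$ is a quadratic polynomial, for large $\mathsf m$ we get
\[
\|J\|_{L^\infty(Q)}\le\frac{C}{\mathsf m^2\mathsf n}\sum_{\text{edges of the arc}}|\mu|(S\cup S').
\]
Any two polynomials $P_S$ with $S\subset Q$ differ by a signed sum of jumps across distinct arcs. Thus, for any one of them, $\|\varphi-P\|_{L^1(Q)}\le CL^{\beta'-2}|\mu|(Q^*)$. Since $\langle a,\mu\rangle$ is a fixed multiple of $\langle\ddv a,\varphi-P\rangle$, this proves \eqref{claim}.

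\step{Step 3: Linearity.} Write $a$ as a fixed cutoff times its Fourier series on $Q$. The coefficients satisfy $\sum(1+|\nu|)^2|\hat a_\nu|\le C\|a\|_{C^4}$. Apply \eqref{claim} once to each of finitely many modes, enough for the tail to be at most $L^{-2}\|a\|_{C^4}$. Include the tail in $a_3$. This gives a linear decomposition.

Let $\varrho$ be a radial mollifier at scale $1/(100L)$, and set
\[
a^Z=\varrho*a_1,\qquad a'=\varrho*a_3+(a-\varrho*a).
\]
These have the stated properties. Up to translation only finitely many configurations of $\cG_{k+1}$ occur in $Q^*$, so the constants are uniform in $k$ and $y$.
\end{proof}

\subsection{The shadowing proposition}
The next statement is the core of the paper. It is proved in Sections \ref{sec:blocks}--\ref{sec:errors}.

\begin{proposition}[\textbf{Shadowing}]\label{shadow}
There are absolute integers $p$ and $M$ with the following property. Let $\mathsf e\ge1$, let $N\ge N_0(\mathsf e)$, and let $\Lambda\ge\Lambda_*(\mathsf e,N)$. Put $\eta=\Lambda^{-2}$ and $\lambda=\Lambda^{\mathsf e}$. Consider a smooth flow $v=\nabla^\perp\Psi$ on a square torus of side at most $\lambda$, for $t\in[0,T]$. Let $d\in M\mathbb N$, and assume that
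\[
\eta^{-1}\le T\le\Lambda^{-p}d^2.
\]
Assume also the following, for $j\le N$.
\begin{enumerate}[(a)]
\item Trajectories satisfy $|\partial_t^j(X-Y)|\le\eta^j|X-Y|$.
\item The set $Z$ is a union of squares of a grid of mesh $d$, without corner contacts. The maps $\Phi_t$ are area-preserving and $2$-bi-Lipschitz, and $Z(t)=\Phi_t(Z)$ is transported by $v$.
\item We have $D_t\omega=\ddv A+g$ and $A:\nabla^2\Psi=\dv\mathfrak q+\mathfrak q_0$, where $A$ is a stress. The functions $\omega,A,g,\mathfrak q,\mathfrak q_0$ are supported in $Z(t)$, at distance at least $\Lambda$ from its boundary, and
\[
|A|,\ |D_t^j\dv A|,\ |\mathfrak q|\le\eta^2,\qquad|\mathfrak q_0|\le\eta/T,\qquad|D_t^j\nabla^ig|\le d^{-2}\quad(i+j\le N+2).
\]
\end{enumerate}
Then there is a smooth flow $v'=v+\nabla^\perp\psi$, with material derivative $D_t'$, such that for $j\le N$:
\begin{enumerate}[(i)]
\item $\supp\omega'\subset Z(t)$ and $|\psi|+|\nabla\psi|+|\nabla v'|\le\Lambda^p$.
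\item Trajectories of $v'$ satisfy $|\partial_t^j(X'-Y')|\le\Lambda^{pj}|X'-Y'|$. At a time when $X'$ meets a trajectory $X$ of $v$, we have $|\partial_t^j(X'-X)|\le\Lambda^{pj}$.
\item $D_t'\omega'=g+e$, where $\supp e\subset Z(t)$, $|e|+|\Delta^{-1}e|\le\Lambda^pd^{-2}$, and $|(D_t')^je|\le\Lambda^{p(j+1)}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{iter}}
Write $K,\Lambda,\Theta$ for $K_q,\Lambda_q,\Theta_q$.

\step{Step 1: Splitting the stress.} Put $A^{(k_q)}=A_q$. Given $A^{(k)}$, take the cutoffs \eqref{cutoffs} with $\ell=\ell_k$. At each time, translate $\vartheta_\nu A^{(k)}$ by $y_\nu-Y_\nu(t)$, apply Lemma \ref{push}, and translate back. Let $A^{(k+1)}$ be the sum of the resulting stresses $a'$. Let $A^Z_k$ be the sum of the stresses $a^Z$ and of $(1-\sum\vartheta_\nu)A^{(k)}$.

The maps in Lemma \ref{push} are linear and independent of time. Lemma \ref{frame} allows us to pass between $D_t$ and the time derivative in the frame of $Y_\nu$. Its constant is independent of $L$, since $L\ll\Lambda$. Therefore
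\[
\|A^{(k+1)}\|_{k+1,q}\le C_NL^{\beta'-2}\|A^{(k)}\|_{k,q}\le L^{-D}\|A^{(k)}\|_{k,q},\qquad\|A_k^Z\|_{k,q}\le C_L\|A^{(k)}\|_{k,q}.
\]
Both $A^{(k)}$ and $A_k^Z$ are supported within $100L\ell_k$ of $\cC_q(t)$. Stop at $k=k_{q+1}$, and set
\[
A^{\rm rem}=A^{(k_{q+1})},\qquad g=\ddv A^{\rm rem},\qquad A^Z=\sum_kA_k^Z,\qquad A=A^Z+B_q .
\]
Then $D_t\omega_q=\ddv A+g$. By \eqref{pars}, $\|A^{\rm rem}\|_{k_{q+1},q}=o(\delta_{q+1})$.

\step{Step 2: The hypotheses of Proposition \ref{shadow}.} Let $Z=Z_{k_{q+1}}$ and $\Phi=\Phi^q$. By \eqref{quiet}, $v_q=\nabla^\perp\Psi_q^\flat$ near the complement of $Z(t)$. So $Z(t)$ is transported by $v_q$. Since $\epsilon_*$ is small, $A$ and $\omega_q$ are supported in $Z(t)$ at distance at least $d_{q+1}/100$ from its boundary. The same then holds for $g=D_t\omega_q-\ddv A$.

On $\supp A^Z$ we have $\Psi_q=\Psi_q^\flat+\psi_q^\sharp$. Moreover, $\supp\psi_q^\sharp$ meets $\supp A_k^Z$ only for $k\le k_q+3$. Write
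\[
A^Z:\nabla^2\psi_q^\sharp=\dv\big(A^Z\nabla\psi_q^\sharp-\psi_q^\sharp\dv A^Z\big)+\psi_q^\sharp\ddv A^Z .
\]
This gives $A:\nabla^2\Psi_q=\dv\mathfrak q+\mathfrak q_0$, with
\begin{equation}\label{physical}
|A|\le C\delta_q,\quad|D_t^j\dv A|\le Cd_qK(\Lambda K)^j,\quad|\mathfrak q|\le C\delta_qd_qK^{1/2},\quad|\mathfrak q_0|\le Cd_q^2K\Theta^{-3/2}.
\end{equation}

Take $\mathsf t=(\Lambda^2K)^{-1}$ as the unit of time. Take as the unit of length a number $\mathsf x$ comparable to $d_{q+1}(\mathsf t/\Theta)^{1/2}$, chosen so that $d=d_{q+1}/(3\mathsf x)\in M\mathbb N$. Then $T=1/\mathsf t$ and $d^2\approx\Theta T$. We may take $\mathsf e=(\sigma+2)/\kappa$.

Up to a factor $\Theta^{1/10}$, the bounds which (c) requires of the four quantities in \eqref{physical} are
\[
d_q^2K\Theta^{-1},\qquad d_qK^{3/2}\Theta^{-1/2}\mathsf t^{-j},\qquad d_q^3K^{3/2}\Theta^{-3/2},\qquad d_q^2K\Theta^{-1}.
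\]
All four hold. The bound on $g$ holds because $\delta_{q+1}\ll\mathsf x^2/\mathsf t^2$, and (a) is Hypothesis \ref{H2}.

Apply Proposition \ref{shadow}, and let $\psi_{q+1}$ be $\psi$ in the original units. Conclusions (i) and (ii) give Hypotheses \ref{H1} and \ref{H2} at stage $q+1$.

\step{Step 3: The new stress.} Work in the rescaled units, and let $A'=\mathcal Re$. Calder\'on--Zygmund estimates in $L^r$ with $r=\log\lambda$ give $|A'|+|\nabla A'|\le\Lambda^{p+1}d^{-2}$.

The kernel of $\mathcal R$ is locally bounded, and its derivatives of order $i\geq1$ are $O(|x|^{-i})$. Differentiate the convolution in Lagrangian coordinates, using (ii) and (iii). This bounds the $j$th material derivatives of $A'$ and $\nabla A'$ by $\lambda^C\Lambda^{pj}$. By Lemma \ref{interp},
\[
|(D_t')^jA'|+|(D_t')^j\nabla A'|\le\Lambda^{p+2}d^{-2}\Lambda^{(p+1)j}.
\]
Near the carpet $A'$ is biharmonic, at distance at least $cd$ from $\supp e$. There the same argument applies to $d^{\,i}\nabla^iA'$ for $i\le N+4$. In the original units $|A'|\le\Theta^{-19/10}d_{q+1}^2$.

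Let $\vartheta'$ be the sum of the cutoffs \eqref{cutoffs} at stage $q+1$, with $\ell=d_{q+1}/1000$. Set
\[
A_{q+1}=A^{\rm rem}+\vartheta'A',\qquad B_{q+1}=(1-\vartheta')A'.
\]
By (ii) and Lemma \ref{frame}, the bounds on $A^{\rm rem}$ persist along $v_{q+1}$. Together with \eqref{pars} this gives Hypothesis \ref{H3} at stage $q+1$. \qed

\section{Building blocks}\label{sec:blocks}

\subsection{Steerable clusters}
Identify $\R^2$ with $\mathbb C$. Point vortices obey $\dot z_a=\frac{i}{2\pi}\sum_{b\ne a}\Gamma_b/(\bar z_a-\bar z_b)$. A \emph{cluster} consists of six \emph{heavy} vortices $z_0,\dots,z_5$ with circulations $-5,1,1,1,1,1$, together with a dipole. The dipole has circulations $\pm\gamma$ at the points $\zeta\pm\gamma\epsilon\varpi/2$.

Write $m_n=\sum\Gamma z^n$ and $I=\sum\Gamma|z|^2$, and let $\mathcal H$ be the Hamiltonian. The contribution of the dipole to $m_n$ and $I$ will be $O(\epsilon)$. Let $y=(m_2,m_3,m_4,z_0)$, computed from the heavy vortices.

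The \emph{reference configuration} is $z_0=0$ and $z_a=\mathrm e^{2\pi ia/5}$, up to rotation. It rotates rigidly, no three of its points are collinear, and it has $y=0$, $m_1=0$ and $I=5$. By the discrete Fourier transform, $(y,m_1,I,\arg m_5)$ are local coordinates for the heavy vortices near it.

\begin{lemma}[\textbf{Steering}]\label{steer}
There are absolute constants $\gamma,\epsilon_1>0$ such that for each $\epsilon_0\in(0,\epsilon_1)$ there are $\epsilon,\epsilon_2>0$ with the following property.

Consider any finite family of clusters. Let the $j$th cluster obey its own point vortex equations with an added velocity $R_j(z,t)$, which may depend on all the clusters. Assume that $R$ is bounded by $\epsilon_2$, and is $\epsilon_2$-Lipschitz in $t$ and in $z\in\ell^\infty$. Let targets $y_j^*$ satisfy $|y_j^*|,|\dot y_j^*|\le\epsilon_1$. Prescribe for each cluster an initial value of $m_1$ of modulus at most $\epsilon_1$.

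Then there are solutions $z^{(n)}$ on $[0,n]$, with these values of $m_1$ and with $y_j(0)=y_j^*(0)$, such that:
\begin{enumerate}[(i)]
\item $|y_j-y_j^*|\le\epsilon_0$, and the vortices of each cluster stay in the disk of radius $2$, at mutual distances at least $c(\epsilon)$;
\item $z^{(n)}$ depends only on $R$ and $y^*$ restricted to $[0,n+1]$, and $|z^{(n+1)}(t)-z^{(n)}(t)|\le C\mathrm e^{t-n}$.
\end{enumerate}
The sequence can be continued as long as $m_1$, $I$ and $\mathcal H$ stay within $\epsilon_1$ of their initial values in every cluster.
\end{lemma}

\begin{proof}
\step{Step 1: One encounter.} Consider the dipole and a single vortex $z_a$ of circulation $\Gamma$. Put $x=(\zeta-z_a)/\epsilon$ and rescale time by $\epsilon^2$. The resulting equations do not contain $\epsilon$. As $\gamma\to0$ they converge to
\[
\dot x=\frac{i}{2\pi}\Big(\frac{\Gamma}{\bar x}-\frac1{\bar\varpi}\Big),\qquad\dot\varpi=-\frac{i\Gamma}{2\pi}\,\frac{\bar\varpi}{\bar x^2}.
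\]
Write $\varpi\bar x=\mathsf b+i\mathsf c$, and normalize $|\varpi|\to1$ at infinity. Then $\mathsf b$ is conserved and $|\varpi|=\exp(\Gamma\mathsf b/|x|^2)$. Also
\[
\frac{d}{dt}|x|^2=\frac{\mathsf c}{\pi|\varpi|^2},\qquad\mathsf c^2=|x|^2\mathrm e^{2\Gamma\mathsf b/|x|^2}-\mathsf b^2,\qquad\frac d{dt}\arg\varpi=\frac{\Gamma(\mathsf c^2-\mathsf b^2)}{2\pi|\varpi|^2|x|^4}.
\]
For $\mathsf b/\Gamma>2\mathrm e$ the orbit has a simple turning point and escapes. As $\mathsf b/\Gamma\downarrow2\mathrm e$, the turning point approaches a nondegenerate double zero of $\mathsf c^2$. So the deflection angle diverges logarithmically, and its derivative in $\mathsf b$ is eventually nonzero. Hence every angle modulo $2\pi$ is attained at a regular point.

Choose such a point for each of the finitely many angles between consecutive segments of the reference configuration, including the angle $\pi$. These regular points persist for small $\gamma$, which we now fix. Near each of them, the state at closest approach is parametrized by the heavy positions, the asymptotic modulus $|\varpi|_\infty\in[1/2,2]$, and the incoming and outgoing directions $\phi^-,\phi^+$ of the three-vortex orbit.

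\step{Step 2: Consecutive encounters.} Let $R=0$, and let $o(1)$ refer to $\epsilon\to0$. Follow the full cluster forward or backward from a closest approach, until the dipole is halfway to the next heavy vortex. Let $\rho$ be the distance from the dipole to the nearest heavy vortex, and let $\mathsf R$ be large.

For $\rho\le\mathsf R\epsilon$, the rescaled motion converges in $C^1$ to the three-vortex motion. For $\rho\ge\mathsf R\epsilon$, use the arclength $l$ of the path of the dipole:
\[
\frac{d\zeta}{dl}=-\frac{i\varpi}{|\varpi|}+O\Big(\frac\epsilon\rho\Big),\qquad\frac{d\varpi}{dl}=O\Big(\frac\epsilon{\rho^2}\Big),\qquad\frac{dz}{dl}=O\Big(\epsilon+\frac{\epsilon^2}{\rho^2}\Big),\qquad\frac{dt}{dl}=O(\epsilon).
\]
Each derivative in the relative position costs a factor $1/\rho$, and $\rho\ge cl$. By Gr\"onwall's inequality, variations of the relative position are $O(\rho)$, while $\varpi$ and its variations change by $O(1/\mathsf R)$. So the halfway data converge in $C^1$ to those of a straight ray in direction $\phi^\pm$, with $|\varpi|=|\varpi|_\infty$ and with the heavy vortices at rest.

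Let $u$ be the difference between $\phi^+$ and the direction of the next target. Let $w$ collect the time, the heavy positions, $|\varpi|_\infty$, and the difference between $\phi^-$ and the direction from the previous target. Match the halfway data and apply the implicit function theorem. Two consecutive encounters $(w,u)$ and $(w',u')$ lie on one orbit exactly when
\begin{equation}\label{cross}
u=\mathsf U(w,u'),\qquad w'=\mathsf W(w,u').
\end{equation}
Here $\mathsf U=o(1)$ in $C^1$. The map $\mathsf W$ is $o(1)$-close in $C^1$ to the projection which sets the last coordinate of $w$ to zero. The elapsed time is $\epsilon$ times a function which is bounded in $C^1$ and bounded below.

If $\epsilon_2$ is small in terms of $\epsilon$, the same holds in the Lipschitz norm for any given perturbation $R_j$. The maps then depend in a Lipschitz way on $R_j$, measured in the supremum norm over the flight.

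\step{Step 3: Following an itinerary.} Fix a finite sequence of targets, the first value of $w$, and the last value $u=0$. In the first $w$ we use the total $m_1$ as a coordinate, which is an $o(1)$ change of variables. Then \eqref{cross} is a contraction on sequences. It remains one for the supremum norm with weight $\exp(C(t_*-t)/\epsilon)$, where $t_*$ is the final time. Here $C$ is chosen so that the weight changes by a factor between $4$ and an absolute constant on each flight.

For the whole family, switch $R$ off smoothly over a time $\epsilon$ before $t_*$, and give each cluster an itinerary reaching past $t_*$. A guess for the trajectories of all clusters determines the perturbations $R_j$, and hence new trajectories. This map is a contraction in the same weighted norm when $\epsilon_2$ is small.

Now advance $t_*$ in increments of $\epsilon$, lengthening the itineraries when needed. Each such change alters the terminal values of $u$ by $o(1)$, and alters $R$ only near $t_*$. The weighted estimate gives (ii). It also shows that all later changes together move the heavy vortices at any given encounter by $o(1)$.

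\step{Step 4: Choosing the itinerary.} A flight from $z_a$ to $z_b$ lasts $(2\pi+o(1))\epsilon|\varpi||z_b-z_a|$. During the flight, $\varpi/|\varpi|=i(z_b-z_a)/|z_b-z_a|+o(1)$. By conservation of impulse in each encounter, the flight changes $\Gamma_az_a$ by $-\gamma^2\epsilon\varpi$ and $\Gamma_bz_b$ by $+\gamma^2\epsilon\varpi$, up to $o(\epsilon)$.

Consider a block of $n_0$ flights, in which a fraction $\mathsf k_{ab}$ of the time is spent between $z_a$ and $z_b$. The mean velocity of the heavy vortices over the block is
\[
V+\gamma^2\sum\mathsf k_{ab}V_{ab}+O(\gamma^2/n_0)+o(1).
\]
Here $V$ is their own point vortex field. The field $V_{ab}$ is given by $\Gamma_a\dot z_a=-\Gamma_b\dot z_b=\frac{i}{2\pi}(\bar z_a-\bar z_b)^{-1}$, with the other vortices at rest. By bouncing repeatedly along each segment, we can approximate any probability vector $\mathsf k$ within $O(1/n_0)$.

At the reference configuration, the differentials of the mutual distances annihilate only rigid motions. So the $V_{ab}$ span $\ker dm_1\cap\ker dI$. On this space, $\ker dy$ is the line of rotations. The functional $\im\sum\Gamma_a\bar z_a\dot z_a$ equals $1/(2\pi)$ on every $V_{ab}$, and equals $5$ on the unit rotation. Hence $dy$ maps the differences of the $V_{ab}$ onto a spanning set.

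For uniform $\mathsf k$ we have $\dot y=0$ by symmetry. So the attainable values of $\dot y$ contain a ball of radius $c\gamma^2$ about $0$. This persists in a neighbourhood of size $C\epsilon_1$, if $\epsilon_1\ll\gamma^2$.

Fix $n_0$ large. Choose each new block so that $y$ moves towards $y^*$ at speed $c\gamma^2/2$, using the current value of $y$ at the end of the previous block. By Step 3, that value is correct up to $o(1)$. So $|y-y^*|$ decreases over any block which starts with $|y-y^*|\ge\epsilon_0/2$. This gives (i).

Finally, at the halfway points $\mathcal H$ equals the Hamiltonian of the heavy vortices plus $\frac{\gamma^2}{2\pi}\log|\varpi|$, up to a constant and $o(1)$. Start with $|\varpi|_\infty=1$ and $I=5$. Since $\epsilon_1\ll\gamma^2$, the assumption on $m_1,I,\mathcal H$ keeps the solution in the region where \eqref{cross} holds, by induction on $t_*$.
\end{proof}

\subsection{Smooth cores}
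From now on $s=\Lambda^{-1}$. We write $\lo$ for a power of $\log\Lambda$ which may change from line to line. Let $G$ be the Green function of the torus, and let $G_0=\frac1{2\pi}\log|x|$.

Consider configurations $(z_a,\Gamma_a)$ on a torus of side at most $\lambda^2$, with $|z_a-z_b|\ge c$ and $c\le|\Gamma_a|\le1/c$. Call a displacement \emph{admissible} if $|\delta z_a-\delta z_b|\le|z_a-z_b|$ and $|\delta\Gamma_a|\le1$. A function of the configuration is \emph{regular of size} $\varepsilon$ if it and each of its derivatives along admissible displacements are $O(\varepsilon\lo)$.

Let $V^0_a=\sum_{b\ne a}\Gamma_b\nabla^\perp G(z_a-z_b)$. Summing over dyadic shells shows that the strain at $z_a$ and the quotients $(V^0_a-V^0_b)/|z_a-z_b|$ are regular of size $1$. So differentiation along $V^0$ preserves regularity.

Fix a smooth, radial, nonincreasing $W$ of unit mass, supported in the unit disk.

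\begin{lemma}[\textbf{Cores}]\label{cores}
For every $N_1$ there are profiles $W_a$ and velocities $V_a$, depending on the configuration, with the following properties. Each $W_a$ has unit mass and zero first moment, and is supported in the disk of radius $2$. The differences $V_a-V_a^0$ and $W_a-W$ are regular of size $s$, the latter in every $C^k$. Put
\[
\Omega_a=\Gamma_as^{-2}W_a\big((x-z_a)/s\big),\qquad v'=\nabla^\perp G*\sum_a\Omega_a.
\]
Then $V\cdot\partial_z\Omega_a+v'\cdot\nabla\Omega_a$, as a function of $(x-z_a)/s$, is regular of size $s^{N_1}$.
\end{lemma}

\begin{proof}
Take $W_a=W\circ\Xi_a$, with $\Xi_a$ area-preserving and close to the identity. In the variable $(x-z_a)/s$, the residual is $\Gamma_a^2s^{-4}\{h_a,W_a\}$. The function $h_a$ is the sum of three terms:
\begin{itemize}
\item the self-induced stream function $G_0*W_a$;
\item $\Gamma_a^{-1}$ times the external stream function, in the frame moving with $V_a$;
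\item $s^2/\Gamma_a$ times a generator of $V\cdot\partial_z\Xi_a$.
\end{itemize}
Only the non-radial part $h_a'$ of $h_a\circ\Xi_a^{-1}$ on the disk of radius $2$ matters. For $\Xi_a=\mathrm{Id}$ and $V=V^0$ it is regular of size $s^2$.

Compose $\Xi_a$ with the time-one flow of a Hamiltonian $\chi_a$, and change $V_a$ by $\delta V_a$. To leading order, $h_a'$ changes by a linear function proportional to $s\,\delta V_a$, plus
\[
\mathcal Af=\Omega_0f+G_0*(wf),\qquad f=\partial_\phi\chi_a,\qquad w=-W'(\rho)/\rho\ge0 .
\]
Here $(\rho,\phi)$ are polar coordinates, and $\Omega_0>0$ is the angular velocity of $W$. On functions with zero circular means, $\mathcal A$ is Fredholm of index zero in every H\"older space.

On the $n$th angular mode, $G_0$ has kernel $-(2|n|)^{-1}(\rho_</\rho_>)^{|n|}$. Translation invariance gives $\mathcal A(\rho\,\mathrm e^{i\phi})=0$. Comparing kernels, $\Omega_0^{-1}G_0w$ has norm at most $1/|n|$ on the $n$th mode, for the norm $\sup|f|/\rho$. So $\mathcal A$ is injective for $|n|\ge2$. For $|n|=1$, positivity of the kernel shows that $\ker\mathcal A$ consists of the linear functions. By symmetry the range is annihilated by $w\rho\,\mathrm e^{\pm i\phi}$, so linear functions complement it.

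Thus if $h_a'$ is regular of size $\varepsilon$, we can cancel it to leading order with $\chi_a$ of size $\varepsilon$ and $\delta V_a$ of size $\varepsilon/s$. Use $\ker\mathcal A$ to keep the first moment zero to leading order, and then translate to make it exactly zero. The neglected terms are quadratic, or contain an additional factor $s^2$. So the new $h_a'$ is regular of size $s\varepsilon$. Repeat this finitely many times.
\end{proof}

\section{New velocity increment}

We now work under the hypotheses of Proposition \ref{shadow}. A quantity is \emph{negligible} if it is $O(\lambda^{-20})$. The symbol $o(1)$ refers to $\Lambda\to\infty$. Exponents in expressions $\Lambda^C$ and $\lambda^C$ are absolute.

\subsection{Positions and circulations}
For a small absolute constant $c$, let $\varsigma$ be a radial bump of unit mass supported in the disk of radius $c/2$. Given a point $x_j(t)$, write $\varsigma_j=\varsigma(x-x_j)$, and let $U_j$ be the disk of radius $c$ about $x_j$. Let $\mathcal L_t\Pi=D_t\Pi-\Pi\cdot\nabla v$, so that $D_t\dv=\dv\mathcal L_t$.

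\begin{lemma}[\textbf{The plan}]\label{plan}
There are smooth curves $x_j(t)$ and circulations $\Gamma_j(t)$, and a vector field $\Pi$, a function $b$ and a matrix field $A^g$ supported in $Z(t)$, with the following properties.
\begin{enumerate}[(i)]
\item The points $x_j$ lie in $Z(t)$. They are at distance at least $10c$ from each other and from $\partial Z(t)$. Every point of $Z(t)$ is within $C$ of one of them. For any trajectory $X$ and $1\le i\le N$, we have $|\partial_t^i(x_j-X)|\le C\eta^i(1+|x_j-X|)$.
\item $|\Gamma_j|+|\Pi|\le C\eta$ and $|b|+|\nabla b|\le C\eta^2$. The quantities $\dot\Gamma_j$, $A^g$, $\dv A^g$ and their first $N$ material derivatives are $O(d^{-2})$. The first $N$ material derivatives of $\Pi$ are $O(\eta^2)$.
\item We have $g=\sum\dot\Gamma_j\varsigma_j+\ddv A^g$, and
\begin{equation}\label{polar}
\omega=\sum\Gamma_j\varsigma_j+\dv\Pi,\qquad\mathcal L_t\Pi=\sum\Gamma_j\varsigma_j(\dot x_j-v)+\dv(A+A^g)+\nabla^\perp b .
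\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
\step{Step 1: The source.} Suppose the curves satisfy (i). Choose weights $\hat\phi_j(x)$, supported within $C$ of $x_j$, with
\[
\sum\hat\phi_j=1,\qquad\sum\hat\phi_j(x)(x_j-x)=0\qquad\text{on }Z(t).
\]
To get them, multiply a fixed wide bump centred at $x_j$ by a suitable affine function of $x_j-x$. The Gram matrix is uniformly invertible, so the weights are smooth functions of the nearby differences $x-x_l$.

Put $\dot\Gamma_j=\int g\hat\phi_j$. Taylor's formula with second-order remainder gives $A^g$, and Lemma \ref{frame} gives its bounds. Each $\Gamma_j$ changes in total by at most $CTd^{-2}\le\eta$. We define $\Pi$ by the second equation in \eqref{polar}, which propagates the first. It remains to choose $x_j$ and $b$ so that $\Pi$ stays bounded.

\step{Step 2: The induction.} Divide $[0,T]$ at times $t_n$ into intervals of length between $1/(2\eta)$ and $1/\eta$. Let $M$ be a large even integer and $\gamma_0=M^2\eta$. In this proof, constants are independent of $M$ unless marked otherwise. Each $\Gamma_j$ will equal $\pm\gamma_0+O(\eta)$, with a fixed sign. At time $t_n$, in the coordinates $\Phi_{t_n}$, we require the following:
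\begin{itemize}
\item the points $x_j$ are the centres of the unit squares of $Z$;
\item in each square of the grid of mesh $M$, the signs form a checkerboard, with at most $C$ exceptions;
\item $|\Pi|\le C_0\gamma_0$.
\end{itemize}
Initially, take a checkerboard and add to each $\pm\gamma_0$ the integral of $\omega$ over its unit square.

On $[t_n,t_{n+1}]$, use the Lagrangian coordinates of $v$ which agree with $\Phi_{t_{n+1}}$ at the final time. They are area-preserving and uniformly bi-Lipschitz, and $\mathcal L_t$ becomes $\partial_t$. We move the points in three phases.

First, the old and the new unit squares form two partitions of $Z$ into sets of area one. By Hall's marriage theorem, we can move the points a bounded distance to the new centres. After this, $|\Pi|\le C\gamma_0$. So the flux of $\Pi$ through each edge of the $M$-grid is $O(M\gamma_0)$, and it vanishes on $\partial Z$. By \eqref{polar}, the numbers of positive and negative points in each $M$-square differ by $O(M)$.

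Second, swap $O(M)$ pairs of opposite signs across each interior edge. Each swap changes the flux through that edge by $2\gamma_0+O(\eta)$, so we can reduce all the fluxes to at most $2\gamma_0$. There are enough points of both signs because $M\ll M^2$. The terms $\dv(A+A^g)$ add only $O(M\eta)$ to each flux. By \eqref{polar}, the imbalance of signs in each $M$-square is now $O(1)$.

Third, permute the points within each $M$-square to restore the checkerboard.

\step{Step 3: The height function.} At the end of the interval there is a field $\Pi'$, supported in $Z$, with the same divergence and the same edge fluxes as $\Pi$, and with $|\Pi'|\le C_0\gamma_0$. To build it in an $M$-square, join the checkerboard in dominoes. Then join the $O(1)$ exceptions and the edge fluxes along paths. Finally, correct for $\omega$ and for the deviations of $\Gamma_j$ from $\pm\gamma_0$; these have density $O(\eta)$ and cost $O(M\eta)$. The constant $C_0$ does not depend on the previous one.

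Since all edge fluxes of $\Pi'-\Pi$ vanish, $\Pi'-\Pi=\nabla^\perp b_0$, where $b_0$ vanishes at the vertices of the grid and outside $Z$. Thus $|b_0|+|\nabla b_0|\le C_M\eta$. Let $b$ be $b_0$ times a bump in time of unit integral. This closes the induction.

\step{Step 4: The paths.} Each phase can be performed without collisions. Move the points first to vacant positions near their targets, and then to the targets. Do this in $C_M$ rounds, in each of which the moving points are far apart. The paths stay in $Z$ and avoid the other points and the vertices of the $M$-grid.

Along a path, choose closely spaced Lagrangian labels. Let $x_j$ interpolate smoothly in time between the corresponding trajectories of $v$. Then (i) follows from (a), and the derivative bounds for $\Pi$ follow from \eqref{polar}.
\end{proof}

Fix a partition of unity $\{\phi_j\}$ on $Z(t)$. We take $\phi_j$ to be a smooth function of the nearby differences $x-x_l$, equal to $1$ on $U_j$, and supported within $C$ of $x_j$. Define
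\[
\chi_j=\Gamma_j\varsigma_j+\dv(\phi_j\Pi).
\]
These are bounded functions of size $O(\eta)$, with $\sum\chi_j=\omega$ and $\int\chi_j=\Gamma_j$. Moreover, $D_t\chi_j=\dot\Gamma_j\varsigma_j+\dv J_j$, where $J_j=\mathcal L_t(\phi_j\Pi)-\Gamma_j\varsigma_j(\dot x_j-v)$ satisfies
\begin{equation}\label{currents}
|J_j|\le C\eta^2,\qquad\sum J_j=\dv(A+A^g)+\nabla^\perp b .
\end{equation}

Let $\bar\Omega_j$ have the same moments as $\chi_j$ up to order three. We take it to be a linear combination of derivatives of $\varsigma_j$. Its coefficients and their first $N$ derivatives are $O(\eta)$. The stream function $\bar\Psi$ of $\sum\bar\Omega_j$ satisfies $|\nabla(\bar\Psi-\Psi)|\le C\eta$ and $|\nabla^2\bar\Psi|\le\eta\lo$.

\subsection{Definition of the new flow}
Place a cluster at each $x_j(t)$. Multiply its lengths by $s$, its circulations by $s^{-2}$, and its times by $s^4$. Add $\Gamma_j(t)$ to the circulation of its central vortex $z_{j,0}$. Replace all vortices by the cores of Lemma \ref{cores}, applied in the units of the clusters with $N_1$ large.

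Let $\Omega_j$ be the total vorticity of the $j$th cluster, and let $\omega'=\sum\Omega_j$. The vortices move with the velocities $V_a$. The central vortex has the additional velocity
\begin{equation}\label{extra}
\big(f_j-\dot\Gamma_j(z_{j,0}-x_j)\big)\big/\big(\Gamma_j-5s^{-2}\big).
\end{equation}
The functions $f_j(t)=O(d^{-2})$ will be chosen below. By Lemma \ref{cores}, $\cE_j=D_t'\Omega_j$ satisfies
\begin{equation}\label{Ej}
\int\cE_j=\dot\Gamma_j,\qquad\int(x-x_j)\cE_j=f_j+\text{negligible},\qquad|\cE_j|\le\Lambda^Cd^{-2}.
\end{equation}

Consider the relative velocity
\[
\mathbf u_j=\sum_{l\ne j}\Gamma_l\nabla^\perp G(x_j-x_l)-\dot x_j .
\]
By \eqref{polar} it is $O(\eta\lo)$. By Lemmas \ref{plan} and \ref{interp}, its $i$th derivative is $O(\Lambda^{i})$ for $i<N$.

In coordinates centred at $x_j$ and in the units of the clusters, each cluster obeys its own equations with a perturbation $R_j$. This consists of $s^3\mathbf u_j$, the fields due to the displacement of the other vortices from their centres, the effect of $\Gamma_j$, the corrections $V-V^0$, and \eqref{extra}. All of these are $O(s\lo)$ in $C^1$. So Lemma \ref{steer} applies when $\Lambda$ is large.

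Put $\tilde\Omega_j=\Omega_j-\bar\Omega_j$. Denote its harmonic moments by
\[
\tilde m_{j,n}=\int(z-x_j)^n\tilde\Omega_j ,
\]
and those of $\bar\Omega_j$ by $\bar m_{j,n}$. We write $P_j=\tilde m_{j,1}$ and $Q_j=\tilde m_{j,2}$, and we prescribe $P_j(0)=0$.

For $n\ge2$, $\tilde m_{j,n}$ is bounded by $C(3s)^{n-2}+C\eta c^n$. Its derivative is bounded by $Cn^2s^{-4}(3s)^{n-2}+C\eta c^n$. This follows by symmetrizing the self-interaction, whose kernel $(z^{n-1}-z'^{\,n-1})/(\bar z-\bar z')$ is bounded. In particular, these constants do not depend on $\epsilon$.

It remains to choose the targets and the $f_j$ so that the impulse, angular impulse and energy of each cluster hardly change.

\section{The momentum and energy increments}

\subsection{Balance laws}
Lift everything periodically to the plane. Let $\mathfrak g$ be the four-dimensional space of pairs $\xi=(\mathsf c,\varphi)$, with $\mathsf c\in\R$ and $\varphi\in\operatorname{span}(x_1,x_2,|x|^2)$ modulo constants. Put $\cD=\mathsf c\,\partial_t+\{\varphi,\cdot\}$. This operator commutes with convolution by $G_0$.

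Suppose that a compactly supported $\Omega$ solves $\partial_t\Omega+\{\Psi,\Omega\}=\cE$. Write $\Psi^e=\Psi-G_0*\Omega$ for the external stream function. Then
\begin{equation}\label{balance}
\frac d{dt}\Big(\langle\Omega,\varphi\rangle-\frac{\mathsf c}2\langle\Omega,G_0*\Omega\rangle\Big)=\langle\cD\Omega,\Psi^e\rangle+\langle\cE,\varphi-\mathsf c\Psi\rangle .
\end{equation}

At a point $x$ moving with velocity $V$, let $\varphi_V$ be the affine function with $\nabla^\perp\varphi_V=V$ that vanishes at $x$. Use the basis
\[
(0,x_1),\quad(0,x_2),\quad(0,\tfrac12|\cdot-x|^2),\quad(1,\varphi_V)
\]
of $\mathfrak g$. We take $V=\dot x_j$ at $x_j$, and $V=v(x)$ at other points. The components of $\Sigma\in\mathfrak g^*$ are called $\Sigma^P\in\R^2$, $\Sigma^I$ and $\Sigma^E$. Set
\[
|\Sigma|=|\Sigma^P|+|\Sigma^I|+s^4|\Sigma^E|.
\]
Moving the base point a distance $r\geq1$ changes $\Sigma^I$ and $\Sigma^E$ by at most $Cr|\Sigma^P|$.

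Define
\[
I_j=\tfrac12\int|x-x_j|^2(\Omega_j-\chi_j),\qquad E_j=\tfrac12\langle\chi_j,G_0*\chi_j\rangle-\tfrac12\langle\Omega_j,G_0*\Omega_j\rangle .
\]
In the units of a cluster, $m_1$, $I$ and $\mathcal H$ equal $sP_j$, $2I_j$ and $s^4E_j$, up to constants and $o(1)$.

Subtract \eqref{balance} for $\chi_j$ from \eqref{balance} for $\Omega_j$. We find that $(\dot P_j,\dot I_j,\dot E_j)$ are the components at $x_j$ of $\Sigma_j^0+\Sigma_j^1+\Sigma_j^2+\Sigma_j^3$, where
\begin{align*}
\Sigma_j^0&=\langle\cD\bar\Omega_j,\bar\Psi_j^e\rangle-\langle\cD\chi_j,\Psi_j^e\rangle,&
\Sigma_j^1&=\langle\cD\tilde\Omega_j,\bar\Psi_j^e-\varphi_{\dot x_j}\rangle+\langle\cD\bar\Omega_j,\tilde\Psi_j^e\rangle,\\
\Sigma_j^2&=\langle\cD\tilde\Omega_j,\tilde\Psi_j^e\rangle,&
\Sigma_j^3&=\langle\cE_j,\varphi-\mathsf c\Psi'\rangle-\langle D_t\chi_j,\varphi-\mathsf c\Psi\rangle .
\end{align*}
Here $\Psi^e_j$, $\bar\Psi^e_j$ and $\tilde\Psi^e_j$ are the external stream functions of the three families $\chi$, $\bar\Omega$ and $\tilde\Omega$. The term with $\varphi_{\dot x_j}$ accounts for the moving base point.

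\subsection{Fluxes and remainders}
For a sequence of vectors $P_j$, define
\[
\|P\|_*=\inf\Big\{\|Y\|_\infty+\lambda^2|Y_0|:\ \sum P_j\varsigma_j=\dv Y+Y_0\Big\},
\]
where $Y$ is a matrix field on the torus and $Y_0$ is a constant vector. Then $c\sup|P_j|\le\|P\|_*\le C\lambda^2\sup|P_j|$. The stream function of the dipoles $-P_j\cdot\nabla\varsigma_j$ is bounded by $\lo\|P\|_*$. Transporting $Y$ by the flow shows that these norms, taken at times less than $1$ apart, are uniformly equivalent.

Divide $[0,T]$ into \emph{steps} of length comparable to $s$. An \emph{edge} in a given step is a pair $(j,l)$ with $|x_j-x_l|\le C_1$ at the start of that step, where $C_1$ is a large absolute constant. A \emph{flux} is an antisymmetric family $F_{jl}\in\mathfrak g^*$ on the edges, and $(\dv F)_j=\sum_lF_{jl}$. A \emph{remainder} is a family $r_j$ with
\begin{equation}\label{rem}
\|r^P\|_*\le Cd^{-2},\qquad|r^I_j|+|r^E_j|\le\Lambda^Cd^{-2}+C\eta/T .
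\end{equation}

\begin{lemma}[\textbf{Folding}]\label{fold}
Let $\cJ$ be a periodic $\mathfrak g^*$-valued vector measure. Suppose that $\Sigma_j=-\int\nabla\phi\cdot\cJ$ whenever $\phi$ is compactly supported, equals $1$ on $U_j$, and vanishes on the other disks $U_l$. Suppose also that $\int\nabla\phi\cdot\cJ=0$ whenever $\phi$ is compactly supported and vanishes on all the disks. Let $\rho=1+\dist(x,Z(t))$ and $\varepsilon\le C$. Assume that on the unit disk about each $x$, outside the $U_l$,
\[
|\cJ^P|\le\varepsilon\rho^{-2},\qquad|\cJ^I|+s^4|\cJ^E|\le\varepsilon\rho^{-1}
\]
in total variation. Then $\Sigma=\dv F+r$, with $|F|\le C\varepsilon$ and $r$ a remainder.
\end{lemma}

\begin{proof}
Since $Z$ has no corner contacts, its boundary has a bi-Lipschitz collar of width comparable to $d$. Reflect across the boundary in this collar. This gives a Lipschitz retraction $\mathsf r$ of a $cd$-neighbourhood of $Z(t)$ onto $Z(t)$. It moves $x$ by at most $C\rho$, and the preimage of a unit disk is covered by boundedly many unit disks.

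Let $\chi$ be a cutoff for this neighbourhood, with $|\nabla\chi|\le C/d$, and equal to $1$ within $cd/2$ of $Z(t)$. Let $\tilde\phi_j=\phi_j\circ\mathsf r$. Testing with $\chi\tilde\phi_j$ gives
\[
F_{jl}=\int\chi\,(\tilde\phi_j\nabla\tilde\phi_l-\tilde\phi_l\nabla\tilde\phi_j)\cdot\cJ,\qquad r_j=-\int\tilde\phi_j\nabla\chi\cdot\cJ .
\]
Changing base points gives $|F|\le C\varepsilon$, $|r^P_j|\le Cd^{-3}$, and $|r_j^I|+s^4|r_j^E|\le Cd^{-2}$.

The field $\sum r_j^P\varsigma_j$ is obtained from $-\nabla\chi\cdot\cJ^P$ by moving a density $O(d^{-3})$ a distance $O(d)$. Also $-\nabla\chi\cdot\cJ^P=\dv((1-\chi)\cJ^P)$, and $(1-\chi)\cJ^P=O(d^{-2})$. After mollifying at unit scale, these two facts give $\|r^P\|_*\le Cd^{-2}$.
\end{proof}

We shall often apply this to pair interactions. For two distributions $\mu_j$ and $\mu_l'$,
\begin{equation}\label{pair}
\langle\cD\mu_j,G_0*\mu_l'\rangle+\langle\cD\mu'_l,G_0*\mu_j\rangle=\mathsf c\,\frac d{dt}\langle\mu_j,G_0*\mu_l'\rangle .
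\end{equation}
So the interaction is antisymmetric, up to a time derivative which we absorb into $E_j$ and $E_l$.

Suppose that the orders of the first nonvanishing moments of $\mu_j$ and $\mu_l'$ add up to at least four. At distance $r$, the antisymmetric part then has force $O(\varepsilon r^{-5})$ and other components $O(\varepsilon r^{-4})$, where $\varepsilon$ measures the size of the pair. Carry it along the segment from $x_j$ to $x_l$. A unit disk is crossed by $O(r^3)$ segments of length comparable to $r$, and only segments with $r\gtrsim\rho$ occur. Hence Lemma \ref{fold} applies.

For pair interactions we compute the weights in that lemma at the start of the step. The resulting flux is then a fixed linear combination of the pair interactions throughout the step.

\begin{lemma}[\textbf{Structure of the balance laws}]\label{structure}
Assume $\|P\|_*\le s^{1/2}$. After changing each $E_j$ by $O(\lo)$, the vector $\mathbf c=(P,I,E)$ satisfies
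\begin{equation}\label{system}
\dot{\mathbf c}=\mathsf A(t)(P,Q,\tilde m_3)+\Sigma^Q+\dv F+r+(f,0,0).
\end{equation}
Here $|F|=o(1)$ and $r$ is a remainder. The term $\Sigma^Q$ is the sum of the antisymmetric interactions of the quadrupoles $Q_j$ and $Q_l$.

The linear operator $\mathsf A$ depends only on the plan. Measure its argument by $\|P\|_*+\sup|Q|+\sup|\tilde m_3|$. Then its $P$-component has norm at most $\eta\lo$ with values in $\|\cdot\|_*$. Its $I$- and $E$-components have norms at most $\eta\lo$ and $C\Lambda$, with values in $\ell^\infty$.

As operators on $\ell^\infty$, the derivatives of $\mathsf A$ up to order $N-2$ are $O(\lambda^C)$. For the block from $P$ to $P$ they are $O(\lo)$.
\end{lemma}

\begin{proof}
The external stream functions are harmonic on $U_j$. So in $\Sigma^1$ and $\Sigma^2$ only the harmonic moments of $\tilde\Omega_j$ matter. The other moments shift $\tilde\Psi$ by a bounded constant, which pairs only with $\dot\Gamma_j$ and gives a remainder. Represent the moments of orders $1,2,3$ by derivatives of $\varsigma_j$. Call what is left the \emph{tail}. The tail and the third moment have size $O(s)$, and their time derivatives have size $O(s^{-3})$.

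\step{Step 1: $\Sigma^0$.} The difference $\bar\Omega_j-\chi_j$ has vanishing moments up to order three. So $\Sigma^0$ is an absolutely convergent sum of pair interactions \eqref{pair} of size $O(\eta^2)$. It is therefore a flux of size $o(1)$ plus a remainder.

\step{Step 2: $\Sigma^1$.} The interactions of a tail with $\bar\Omega_l$ are again pair interactions of size $o(1)$. The other terms are linear in $P$, $Q$ and $\tilde m_3$.

Time derivatives of these moments occur only in the $E$-component, multiplied by derivatives of $\bar\Psi_j^e-\varphi_{\dot x_j}$. We integrate these terms by parts in time, absorbing the total derivative into $E_j$. The coefficients are $O(\eta\lo)$, and their derivatives are $O(\Lambda)$ by Lemma \ref{interp}. This defines $\mathsf A$. The derivative bounds follow from Lemma \ref{plan}; the block from $P$ to $P$ has a kernel decaying like $r^{-2}$.

It remains to bound the force in the norm $\|\cdot\|_*$. Write the three moments as $-\dv\mathbf p$, with $\mathbf p$ supported in the disks $U_j$. Decompose $\mathbf p=-\nabla\tilde\psi+\nabla^\perp a+\text{const}$. Both $\tilde\psi$ and $a$ are bounded by $\lo$ times the norm of the argument.

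Let $\bar v=\nabla^\perp\bar\Psi$ and $\bar\Omega=\Delta\bar\Psi$. Self-forces cancel, so the force on cluster $j$ is the integral over $U_j$ of $\mathbf p\cdot\nabla\bar v+\bar\Omega\nabla^\perp\tilde\psi$. This density is supported in the disks. Since $\Delta\bar v=\nabla^\perp\bar\Omega$, it equals
\[
-\dv(\tilde\psi\nabla\bar v)+\nabla^\perp(\tilde\psi\bar\Omega)+\{a,\bar v\}+\text{const}\cdot\nabla\bar v .
\]
This is the divergence of a field of the claimed size.

\step{Step 3: $\Sigma^2$.} Interactions between moments of order at least two are pair interactions. Apart from $\Sigma^Q$, they have size $O(s)$.

For the terms containing a dipole, let $\psi_1$ be the stream function of the dipoles, and let $\psi_2=\tilde\Psi-\psi_1/2$. Up to a time derivative of size $o(1)$, Green's formula shows that these terms equal
\[
\int_{U_j}\dv\cJ,\qquad\cJ=\psi_2\nabla\cD\psi_1-(\cD\psi_1)\nabla\psi_2 .
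\]
Outside the disks, $\cJ$ is divergence-free, $|\psi_1|\le s^{1/2}\lo$ and $|\psi_2|\le\lo$. Gradient estimates for harmonic functions give
\[
|\cJ^P|\le s^{1/2}\lo\rho^{-2},\qquad|\cJ^I|\le s^{1/2}\lo\rho^{-1}.
\]

Together with the other steps, this proves the $P$-component of \eqref{system}. That component gives $\|\dot P\|_*\le C$. Now differentiate $\psi_1=-\sum P_j\cdot\nabla G(x-x_j)$ along the flow. The gradient in $y$ of $\nabla^2G(x-y)(v(x)-v(y))$ is $O(\eta|x-y|^{-2})$. Hence $|D_t\psi_1|\le\lo$ outside the disks, and so $|\cJ^E|\le\lo\rho^{-1}$. Lemma \ref{fold} applies with $\varepsilon=o(1)$.

\step{Step 4: $\Sigma^3$.} By \eqref{Ej}, the difference $\langle\cE_j,\varphi-\mathsf c\Psi'\rangle-\langle\dot\Gamma_j\varsigma_j,\varphi-\mathsf c\Psi\rangle$ is $(f_j,0,0)$ plus a remainder. Here we use \eqref{psibound} below, which only needs $\|P\|_*\le1$.

What is left is $\int J_j\cdot\mathbf k$, where $\mathbf k=\nabla(\varphi-\mathsf c\Psi)$. For $\xi$ in the basis at $x_j$, the field $\mathbf k$ is bounded near $x_j$. Write
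\[
\int J_j\cdot\mathbf k=\sum_l\int(\phi_lJ_j-\phi_jJ_l)\cdot\mathbf k+\int\phi_j\Big(\sum_lJ_l\Big)\cdot\mathbf k .
\]
The first sum is the divergence of a flux of size $O(\eta^2)$. In the second term, insert \eqref{currents} and integrate by parts. All terms containing $\nabla\phi_j=\sum_l(\phi_l\nabla\phi_j-\phi_j\nabla\phi_l)$ are such fluxes too.

Since $A$ is traceless, $A:\nabla^2\varphi=0$. So the only other terms are
\[
\mathsf c\int\phi_jA:\nabla^2\Psi-\int\phi_jA^g:\nabla\mathbf k .
\]
They have no $P$-component. By hypothesis (c) and Lemma \ref{plan}, they are a flux of size $O(\eta^2)$ plus a remainder.
\end{proof}

\subsection{Exchanges between clusters}
The interaction of two quadrupoles is
\[
\langle\mu_j,G_0*\mu_l\rangle=-\frac3{4\pi}\re\frac{Q_jQ_l}{z_{jl}^4},\qquad z_{jl}=x_j-x_l .
\]
The force and torque depend only on $\varkappa=Q_jQ_l$. Up to terms of order $\eta$, the antisymmetric part of the $E$-component is $-\frac3{8\pi}\re\big((\dot Q_jQ_l-Q_j\dot Q_l)z_{jl}^{-4}\big)$.

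Fix a small absolute constant $\varepsilon_*$. To activate a pair $(j,l)$ during a step, choose frequencies $\nu_1\in[1,2]$ and $\nu_2\in[3,4]$. Add
\begin{equation}\label{ops}
\sum_{i=1,2}\varepsilon_*^{-1/2}\varkappa_i(t)\mathrm e^{\mathrm i\nu_it/s^4}\ \text{ to }Q_j,\qquad\sum_{i=1,2}\varepsilon_*^{1/2}\vartheta(t)\mathrm e^{-\mathrm i\nu_it/s^4}\ \text{ to }Q_l .
\end{equation}
Here $\vartheta$ is a cutoff for the step, equal to $1$ on the supports of the $\varkappa_i$. The non-oscillating part of the interaction has $\varkappa=\varkappa_1+\varkappa_2$. Its $E$-component is $\frac3{4\pi}s^{-4}\sum\nu_i\im(\varkappa_i/z_{jl}^4)$, to leading order. So $\varkappa$ and the energy exchange can be prescribed independently.

Every edge is a side of a triangle of points $x_j$ with bounded diameter and area bounded below. We claim that the three sides of such a triangle can produce any three elements of $\mathfrak g^*$ with zero sum.

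Indeed, suppose that three infinitesimal rigid motions, one at each vertex, annihilate all the resulting forces and torques. Then they preserve $Q_jQ_l/z_{jl}^4$ on each side. So they preserve the side lengths, and the triangle rotates rigidly. Its angular velocity is the mean of the angular velocities at the two ends of each side. Hence the three motions coincide. This proves the claim for forces and torques, and the energy can be exchanged separately.

Therefore, let $F^{\rm nom}$ be any flux which is supported in the middle half of a step, varies on the time scale $s$, and has $|F^{\rm nom}|\le\varepsilon_*$. There is a sum $Q^{\rm op}$ of terms \eqref{ops}, with $|\varkappa_i|\le C\varepsilon_*$, whose intended interactions produce $\dv F^{\rm nom}$, up to a flux of size $o(1)$. We fix $\varepsilon_*$ so small that $|Q^{\rm op}|,\ s^4|\dot Q^{\rm op}|\le\epsilon_1/2$.

Choose the frequencies from a finite set, in such a way that two pairs within distance $R_0$ of each other never share a frequency. The large constant $R_0$ is fixed below.

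\subsection{The feedback}\label{sec:feedback}
For a function $\mathsf f$ on a step $[t_n,t_{n+1}]$, let
\[
[\mathsf f]=\max_{i\le N}\Big|\frac1s\int_{t_n}^{t_{n+1}}\mathsf f(t)\Big(\frac{t-t_n}s\Big)^idt\Big| .
\]
For a flux, we apply this to its components in the basis at one end of the edge, with weight $s^4$ on the $E$-component.

Let $\mathsf f^\dagger$ be a smooth function, supported in the middle half of step $n+2$, whose moments up to order $N$ are opposite to those of $\mathsf f$. We choose it linearly from a fixed finite-dimensional space, so that $|\mathsf f^\dagger|+s|\dot{\mathsf f}^\dagger|\le C_N[\mathsf f]$. We call $\mathsf f+\mathsf f^\dagger$ an \emph{atom}.

On each step, the target of cluster $j$ is
\[
y_j^*=\big(\bar m_{j,2}+Q_j^{\rm op}+Q_j^{\rm c},\ s^{-1}(\bar m_{j,3}+m_j^{\rm c}),\ 0,\ 0\big).
\]
Here $Q^{\rm op}$ realizes a flux $F^{\rm nom}$. The quantities $F^{\rm nom}$, $Q^{\rm c}$ and $m^{\rm c}$ vanish on the first two steps. Afterwards we define them, on step $n+2$, from the solution on step $n$:
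\begin{equation}\label{rule}
F^{\rm nom}=(F^{\rm dev})^\dagger,\qquad Q^{\rm c}=(Q-Q^{\rm c})^\dagger,\qquad m^{\rm c}=(\tilde m_3-m^{\rm c})^\dagger .
\end{equation}
The flux $F^{\rm dev}$ consists of $F$ from \eqref{system} and the folded unintended part of $\Sigma^Q$. Thus, up to a remainder,
\[
\Sigma^Q+\dv F=\dv(F^{\rm nom}+F^{\rm dev}).
\]
The flux $F^{\rm nom}$ on step $n+2$ is carried by the edges of step $n$.

These choices are made in the middle of step $n+1$. A step lasts about $s^{-3}$ units of cluster time. By Lemma \ref{steer}(ii), later choices change the solution on step $n$ by $O(\exp(-cs^{-3}))$. Such changes contribute only negligible errors below.

We check that the targets are admissible. Lemma \ref{steer}(i) gives
\[
[Q-Q^{\rm c}]+s^{-1}[\tilde m_3-m^{\rm c}]\le C_N\epsilon_0+o(1),
\]
because $Q^{\rm op}$ oscillates on the time scale $s^4$. Hence $Q^{\rm c}$, $m^{\rm c}/s$ and $Q-Q^{\rm op}$ are $O(C_N\epsilon_0)$. Also $|F^{\rm dev}|\le C$. The unintended interactions are of three kinds.
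\begin{itemize}
\item Products of terms \eqref{ops} whose frequencies do not cancel oscillate. They contribute $o(1)$ to $[F^{\rm dev}]$.
\item Products whose frequencies cancel come from clusters at distance at least $R_0-C$. They contribute at most $C_N\varepsilon_*/R_0$.
\item Products containing $Q-Q^{\rm op}$ contribute at most $C_N\epsilon_0+o(1)$. In the $E$-component we use $|\dot Q|\le Cs^{-4}$. We first integrate by parts if the derivative falls on $Q-Q^{\rm op}$ and the other factor is $Q^{\rm op}$.
\end{itemize}
Choose $R_0$ large, then $\epsilon_0$ small, and then $\Lambda$ large. It follows by induction that $|F^{\rm nom}|\le\varepsilon_*$ and that the targets satisfy the hypothesis of Lemma \ref{steer}.

\subsection{Closing the estimates}
By \eqref{rule}, the functions $Q$, $\tilde m_3$ and $F^{\rm nom}+F^{\rm dev}$ are sums of atoms. The $n$th atom is supported on steps $n$ and $n+2$. On the window formed by steps $n$, $n+1$ and $n+2$, let $\mathbf c_n$ solve the linear system \eqref{system} with zero initial value. As forcing we keep only the $n$th atoms. Set $\mathbf c_n=0$ outside this window. Gr\"onwall's inequality gives
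\[
\|P_n\|_*+|I_n|+s^4|E_n|\le Cs .
\]

The value of $\mathbf c_n$ at the end of the window is an integral of the atoms against a kernel. By Lemma \ref{structure}, this kernel has $N-2$ time derivatives of size $O(\lambda^C)$. Subtracting its Taylor polynomial, we find that the final value is $O(\lambda^Cs^{N-2})$. This is negligible when $N\ge N_0(\mathsf e)$.

Therefore $\mathbf c^\circ=\mathbf c-\sum\mathbf c_n$ has negligible jumps between steps, and solves
\[
\dot{\mathbf c}^\circ=\mathsf A(P^\circ,0,0)+r+(f,0,0).
\]
We can now choose $f$. On step $n+2$, let $f$ be a fixed bump in time multiplied by a constant sequence. Choose the sequence so that $\int f\,dt$ cancels the change in $P^\circ$ over step $n$ that is not due to $f$. Then $P^\circ$ contains only the changes from the last three steps. By \eqref{rem},
\[
\|P^\circ\|_*\le Csd^{-2},\qquad\|f\|_*\le Cd^{-2}.
\]
Over the whole time interval, $I^\circ$ and $E^\circ$ change by at most $T(\Lambda^Cd^{-2}+C\eta/T)$. This is $o(1)$ if $p$ is a sufficiently large absolute constant. We conclude that
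\begin{equation}\label{closed}
\|P\|_*\le Cs,\qquad|I_j(t)-I_j(0)|+s^4|E_j(t)-E_j(0)|=o(1).
\end{equation}

These estimates apply to each of the solutions $z^{(n)}$ of Lemma \ref{steer}. They improve the assumption of Lemma \ref{structure} and the continuation condition of Lemma \ref{steer}. So the construction continues up to time $T$.

\section{Error estimates}\label{sec:errors}

We finish the proof of Proposition \ref{shadow}.

\step{Step 1: Size of the increment.} The support of $\omega'$ lies in $\bigcup U_j\subset Z(t)$. Each $\Omega_j-\chi_j$ has zero mass and first moment $P_j$, and is bounded by $\Lambda^C$. Hence
\[
\omega'-\omega=-\dv\sum P_j\varsigma_j+\ddv Y,\qquad|Y|\le\Lambda^C .
\]
Splitting the Green function at unit distance gives
\begin{equation}\label{psibound}
|\psi|+|\nabla\psi|\le\Lambda^C(1+\|P\|_*).
\end{equation}
The cores are smooth at scale $s^2$, so also $|\nabla v'|\le\Lambda^C$. With \eqref{closed} this proves (i).

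\step{Step 2: Size of the error.} By Lemma \ref{plan},
\[
e=\sum(\cE_j-\dot\Gamma_j\varsigma_j)-\ddv A^g .
\]
By \eqref{Ej}, this equals $-\dv\sum f_j\varsigma_j+\ddv Y'$ up to a negligible term, where $|Y'|\le\Lambda^Cd^{-2}$. Since $\|f\|_*\le Cd^{-2}$, we get $|e|+|\Delta^{-1}e|\le\Lambda^Cd^{-2}$.

\step{Step 3: Time derivatives.} The positions $z_a-x_j$ solve an ordinary differential equation on a bounded subset of $\ell^\infty$. Its coefficients involve $\mathbf u_j$, the differences $x_j-x_l$, the functions $f_j$, $\Gamma_j$, $\dot\Gamma_j$, and regular functions of the configuration. By Lemma \ref{plan}, the derivatives of $(x_j)$ are admissible displacements. Repeated differentiation gives
\[
|\partial_t^i(z_a-z_b)|\le\Lambda^{Ci}|z_a-z_b|,\qquad i\le N.
\]

Let $X'$ be a trajectory of $v'$. Write $\nabla v'(X')$ as a sum over the cores, and differentiate. The near cores cost a factor $\Lambda^C$ for each derivative, and the far ones sum to a logarithm. By induction on $i$ and the mean value theorem,
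\[
|\partial_t^i(X'-z_a)|\le\Lambda^{Ci}(|X'-z_a|+1),\qquad|\partial_t^i(X'-Y')|\le\Lambda^{Ci}|X'-Y'| .
\]

Both $v$ and $v'$ have mean zero. Averaging over $Y$ and $Y'$ therefore gives $|\partial_t^NX|+|\partial_t^NX'|\le\lambda\Lambda^{CN}$. By \eqref{psibound}, $|X-X'|\le1$ within time $\Lambda^{-C}$ of a meeting. Lemma \ref{interp} now gives the second part of (ii).

Finally, $\cE_j$ consists of the residual of Lemma \ref{cores} and terms linear in $\dot\Gamma$ and in \eqref{extra}. So its $i$th material derivative is at most $\Lambda^{C(i+1)}$ for $i\le N$. The same holds for $g$, by (ii) and Lemma \ref{frame}. This proves (iii).

All exponents $C$ in this section are absolute. Constants depending on $N$ and $\mathsf e$, and powers of $\log\Lambda$, are absorbed by taking $\Lambda$ large. So $p$ can be taken absolute. \qed

\section{Appendix}

We record two facts from calculus.

\begin{lemma}[\textbf{Interpolation}]\label{interp}
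Suppose that $|\mathsf f|\le a$ and $|\mathsf f^{(n)}|\le a\Lambda^nK^n$ on an interval of length at least $1/(\Lambda K)$. Then $|\mathsf f^{(j)}|\le C_na(\Lambda K)^j$ for $j\le n$.
\end{lemma}

This is the Landau--Kolmogorov inequality. We use it with $n\ge N-2$, so large that $\Lambda^n$ absorbs the powers $\lambda^C$ in a crude bound for the top derivative.

\begin{lemma}[\textbf{Changing the trajectory}]\label{frame}
Let $X$ and $X'$ be curves with $X(t_0)=X'(t_0)$ and $|\partial_t^j(X-X')(t_0)|\le\ell K^j$ for $j\le N$. Suppose that at $t_0$,
\[
\big|\partial_t^j\big[(\nabla^i\mathsf f)(X(t),t)\big]\big|\le a\,\ell^{-i}K^j\qquad\text{for }j\le N,\ i+j\le n.
\]
Then the same bounds hold along $X'$, with $C_na$ in place of $a$.
\end{lemma}

\begin{proof}
Put $\mathsf F(y,t)=\mathsf f(X(t)+y,t)$. The hypothesis bounds the mixed derivatives of $\mathsf F$ at $(0,t_0)$. Apply the chain rule to $(\nabla^i_y\mathsf F)(X'(t)-X(t),t)$.
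\end{proof}

\end{document}
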